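\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand\mbR{{\mathbb R}}
\newcommand\mbZ{{\mathbb Z}}
\newcommand\mcX{{\mathcal X}}
\newcommand\mcS{{\mathcal S}}
\newcommand\mcL{{\mathcal L}}
\DeclareMathOperator\E{E}
\DeclareMathOperator\KL{KL}
\DeclareMathOperator\err{err}

\title{Packing Bounds Characterize Pure Privacy\\ for Arbitrary Summaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lower bounds for pure differential privacy are usually proved by \emph{packing}: when many nearby datasets have well separated answers, no private mechanism is accurate on all of them. We show that, up to polylogarithmic factors, this is the only obstacle to releasing any summary with $k$ real coordinates. If packing does not rule out maximum error $\alpha$ at budget $\epsilon$, then error $O(\alpha\log^2k)$ is achievable at budget $O(\epsilon\log^{10}k)$. The summary may be nonlinear or defined only under a promise, and the loss does not depend on the sample size, the record space, or the range of the summary. Earlier general mechanisms lose a factor of order $k$. Our proof builds on an idea from private functional data analysis, that of penalizing an estimate in the Cameron--Martin norm of the Gaussian noise added to it. A separate argument gives a loss of $2^{O(\sqrt{\log k})}$ in every norm. As consequences, we obtain an equivalence between pure privacy and robust list decoding in all dimensions, and the optimal error $\tilde\Theta(T^{1/4})$ for the offline release of all distinct counts of a turnstile stream under pure event-level privacy.
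\end{abstract}

\section{Introduction}

Agencies and research groups seldom publish a single number. A typical release is a long table, a curve over time, or a matrix of pairwise quantities, and its entries are often nonlinear functions of the records. \emph{Pure differential privacy}, or pure DP \cite{DMNS}, is the strictest of the standard guarantees for such a release. For a given summary, one would like to know how much accuracy it costs.

One source of cost is easy to describe. Suppose that by changing $r$ records one can produce many more than $e^{\epsilon r}$ answers that are far from one another. An accurate $\epsilon$-DP mechanism would have to give probability about $e^{-\epsilon r}$ to the vicinity of each, which is impossible. This \emph{packing argument} \cite{HT,BKN,De} has been the main tool for pure DP lower bounds since 2010; see \cite{Vadhan}. We study its converse. If a summary admits no such family of answers, must an accurate private mechanism exist?

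\medskip
{\bf Related Work:} The converse is known for particular classes of summaries. For linear queries with Euclidean error, Hardt and Talwar \cite{HT} matched their volume bounds up to polylogarithmic factors under the hyperplane conjecture. Bhaskara et al.\ \cite{BDKT} removed that assumption, and \cite{NTZ,BBNS} study small datasets. Global covers describe private learning at a fixed accuracy \cite{BNS,BKSW}. Beyond these classes, matching a packing bound has called for a new mechanism for each problem. For the maximum error of counting queries, even the exponent of the sample size was matched only recently \cite{Fitz}; see also \cite{Zou}.

For general summaries, the main tool is the exponential mechanism \cite{MT} with the \emph{inverse sensitivity} score, which Asi and Duchi \cite{AD} showed to be nearly optimal for real-valued summaries. Asi, Ullman and Zakynthinou \cite{AUZ} and Hopkins et al.\ \cite{HKMN} use this score to turn robust estimators into private ones. The conversion loses a factor of the dimension, so the resulting equivalence \cite{AUZ} is confined to low dimensions. We know of no earlier general converse to the packing argument whose loss is smaller than a power of the dimension.

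Our starting point comes from functional data. Extending Hall, Rinaldo and Wasserman \cite{HRW}, Mirshani, Reimherr and Slavkovi\'c \cite{MRS} analyze Gaussian perturbations through their Cameron--Martin densities. They observe that penalizing an estimate in the Cameron--Martin norm of the noise controls its sensitivity, so that a little extra smoothing saves a great deal of noise. Their guarantees are for approximate DP, and they do not consider packing or optimality.

\medskip
{\bf Our Contribution:} We prove the converse for every summary with values in $\mbR^k$. Under maximum error, the loss is $O(\log^{10}k)$ in the budget and $O(\log^2k)$ in the error (Theorem \ref{t:main}). Under any other norm, it is $2^{O(\sqrt{\log k})}$ in both (Theorem \ref{t:metric}). The only assumption on the datasets is that they form a metric space. Determining the cost of pure DP thus reduces, up to these factors, to counting well separated answers. These are existence results, and our mechanisms are not computationally efficient.

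The main step is a new use of the penalty from \cite{MRS}. We treat the vector of answers as a curve and fit it by a mixture of the answers of nearby datasets. With the Cameron--Martin penalty, the fit moves like the \emph{square root} of the number of changed records. Such a fit can be released under pure DP with Gaussian-sized error. Each noisy release then lets us smooth the next fit more heavily, which doubles the number of coordinates we can afford to release.

Several supporting devices are borrowed. Envelopes of densities appear in the extension theorem of Borgs et al.\ \cite{BCSZ} and, for counting queries, in Fitzsimons \cite{Fitz}. Raskhodnikova and Smith \cite{RS} use convex programs to build stable versions of a statistic. Our passage from average to maximum error follows the pattern of boosting for queries \cite{DRV}, with random pools as in group testing. Theorem \ref{t:metric} adapts the ball-growing argument for random partitions \cite{CKR,MN}.

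\medskip
{\bf Organization:} Section 2 fixes notation and explains where the factor of $k$ comes from. Section 3 contains the main results, first for mean square error and then for full releases. Section 4 treats statistical estimation, Section 5 applies the results to distinct counts, and Section 6 lists what remains open. The longer proofs are in the Supplemental Material.

\section{Background}

\subsection{Differential Privacy}

Datasets are points of a metric space $(\mcX,d)$. Usually $d(x,y)$ counts the records in which $x$ and $y$ differ. A \emph{mechanism} assigns an output distribution $P_x$ to each $x\in\mcX$.

\begin{definition}[\cite{DMNS}]
A mechanism is $\epsilon$-DP if $P_x(E)\le e^{\epsilon d(x,y)}P_y(E)$ for all $x,y\in\mcX$ and all measurable $E$.
\end{definition}

When $d$ is the path metric of a neighboring relation, this is the usual definition. Budgets add under adaptive composition, while postprocessing and data-independent randomness are free.

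A \emph{release problem} is a nonempty set $\mcS\subset\mcX\times\mbR^k$. We call $(x,\theta)\in\mcS$ an \emph{instance} and $\theta$ its \emph{answer}. A summary $f:\mcX\to\mbR^k$ is identified with its graph, and more general sets $\mcS$ express promises about the data. A mechanism is \emph{$\alpha$-accurate} if, on every instance $(x,\theta)$, its output is within $\alpha$ of $\theta$ with probability at least $3/4$. Privacy is required on all of $\mcX$.

Distances between answers are in the maximum norm unless we say otherwise. In that norm, the coordinatewise median of $O(\log(2/\beta))$ independent runs fails with probability at most $\beta$. The answers within reach of $x$ are
\[
\mcS(x,r)=\{\theta:\ (y,\theta)\in\mcS\text{ for some }y\text{ with }d(x,y)\le r\}.
\]
A set is \emph{$\alpha$-separated} if its points are pairwise more than $\alpha$ apart, and $N(B,\alpha)$ is the supremum of the sizes of $\alpha$-separated subsets of $B$. Every point of $B$ is within $\alpha$ of any maximal such subset. Throughout, $L=1+\log k$, and $C$ is an absolute constant that may change from line to line.

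\subsection{Gaussian Perturbations}

Let $Z$ be standard Gaussian noise on $m$ evaluation points. Its Cameron--Martin norm is the Euclidean norm of the $m$ values, and the law of $u+Z$ has density
\begin{equation}\label{e:cm}
z\mapsto\exp\{\langle u,z\rangle-\|u\|_2^2/2\}
\end{equation}
with respect to the law of $Z$. Ratios of these densities are unbounded, so releasing $u_x+Z$ does not give pure DP. Lemma \ref{l:env} repairs this when $u_x$ varies slowly enough.

\subsection{Exponential Mechanism Example}

Suppose each $\mcS(x,r)$ is covered by $e^{\kappa r}$ balls of radius $\alpha$. A natural plan is to cut $\mbR^k$ into cubes of side $2\alpha$ and choose a cube with a weight that decays exponentially in the number of records needed to reach it. But one ball can meet $2^k$ cubes, so this analysis needs a budget of order $k\kappa$. Randomly shifted cubes of side $O(k\alpha)$ restore the budget (Lemma \ref{l:loc}), but then the factor of $k$ appears in the error. The difficulty is that each dataset has its own small cover, and the covers of different datasets need not agree.

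\section{Private Releases from Packing Bounds}

The following condition says that the packing argument finds no obstacle.

\begin{definition}\label{d:pack}
A release problem $\mcS$ satisfies the \emph{$(\kappa,\alpha)$-packing condition}, where $\kappa,\alpha>0$, if
\begin{equation}\label{e:pack}
N(\mcS(x,r),\alpha)\le e^{\kappa r}\qquad\text{for all }r\ge0
\end{equation}
at every dataset $x$ that belongs to an instance.
\end{definition}

The necessity of this condition is classical \cite{HT,BKN}.

\begin{theorem}\label{t:lower}
If $\mcS$ has an $\epsilon$-DP, $\alpha$-accurate mechanism, then $N(\mcS(x,r),2\alpha)\le e^{2\epsilon r}$ for all $x\in\mcX$ and $r\ge0$. This holds for any metric on the answers.
\end{theorem}
\begin{proof}
Take a $2\alpha$-separated set of $n\ge2$ points in $\mcS(x,r)$. The balls of radius $\alpha$ around them are disjoint, and each has $P_x$-probability at least $\frac34e^{-\epsilon r}$. Hence $2\le n\le\frac43e^{\epsilon r}$. This forces $e^{\epsilon r}>\frac43$, and so $n\le e^{2\epsilon r}$.
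\end{proof}

\subsection{Releases in Mean Square}\label{s:ms}

We first replace the density \eqref{e:cm} by an upper envelope over all datasets.

\begin{lemma}\label{l:env}
Suppose that $u:\mcX\to\mbR^m$ satisfies $\|u_x-u_y\|_2^2\le\lambda d(x,y)$ for all $x,y$. Draw $z$ with Lebesgue density proportional to
\[
g_x(z)=\sup_{y\in\mcX}\exp\Big\{-\frac12\|z-u_y\|_2^2-\frac\lambda2d(x,y)\Big\}.
\]
This mechanism is $\lambda$-DP, and $\|z-u_x\|_2\le4\sqrt m$ with probability at least $1-e^{-m}$.
\end{lemma}

An ordinary sensitivity bound has $d(x,y)^2$ in place of $d(x,y)$. We obtain the stronger hypothesis by regularization.

Let $\Theta$ be a finite set of candidates. Each $\eta\in\Theta$ has a curve $h_\eta:\Omega\to[0,A]$ on a finite probability space $(\Omega,\mu)$, and a cost $\rho_x(\eta)\in[0,\infty)$ satisfying
\[
|\rho_x(\eta)-\rho_y(\eta)|\le d(x,y).
\]
In our application, $\rho_x(\eta)$ is the distance from $x$ to the datasets whose answer is $\eta$. Call $(x,\theta)$ \emph{regular} if $\rho_x(\theta)=0$ and, in the maximum norm on $\Omega$,
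\[
N(\{h_\eta:\rho_x(\eta)\le r\},1)\le e^r\qquad\text{for all }r\ge0.
\]
For a distribution $\nu$ on $\Theta$, put $h_\nu=\sum_\eta\nu(\eta)h_\eta$ and $\rho_x(\nu)=\sum_\eta\nu(\eta)\rho_x(\eta)$.

Assume that $A$ and $J\ge1$ are integers with $\log|\Theta|\le2^J$ and $A\ge11J$. For $\ell=1,\dots,J$, draw a public sample of
\[
m_\ell=18\cdot2^\ell A^5
\]
independent points from $\mu$. Write $\|\cdot\|_\ell$ for the root mean square over sample $\ell$, and $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$. For $\ell=0,\dots,J-1$, the mechanism takes two steps.
\begin{enumerate}
\item \emph{Smooth.} Compute, but do not publish, a minimizer $\nu_x^\ell$ of
\begin{equation}\label{e:fit}
Q_x^\ell(\nu)=\|z_\ell-h_\nu\|_\ell^2+\frac1{A^2}\|h_\nu\|_{\ell+1}^2+\frac A{2^\ell}\rho_x(\nu),
\end{equation}
where the first term is omitted when $\ell=0$. Let $v_x^\ell=h_{\nu_x^\ell}$.
\item \emph{Release.} Apply Lemma \ref{l:env}, with $\lambda=36A^8$, to the values of $v_x^\ell$ on sample $\ell+1$. Publish the result $z_{\ell+1}\in\mbR^{m_{\ell+1}}$.
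\end{enumerate}
The output is a candidate $\hat\theta\in\Theta$ minimizing $\|z_J-h_{\hat\theta}\|_J$, with ties broken in a fixed order.

As in \cite{MRS}, the middle term of \eqref{e:fit} is a multiple of the squared Cameron--Martin norm of the noise about to be added. Given the earlier releases, the data enter only through the last term, whose weight halves in every round.

\begin{lemma}\label{l:fit}
Fix the samples and $z_\ell$. For all $x,y\in\mcX$,
\begin{equation}\label{e:sens}
m_{\ell+1}\|v_x^\ell-v_y^\ell\|_{\ell+1}^2\le36A^8d(x,y).
\end{equation}
If $\rho_x(\theta)=0$, then $\rho_x(\nu_x^0)\le1/A$, and for $\ell\ge1$,
\begin{equation}\label{e:oracle}
\|v_x^\ell-h_\theta\|_\ell^2+\frac A{2^\ell}\rho_x(\nu_x^\ell)\le\|z_\ell-h_\theta\|_\ell^2+1.
\end{equation}
\end{lemma}

By \eqref{e:sens}, every round costs the same budget although the samples double. The coefficient $1$ on the right of \eqref{e:oracle} makes the errors of successive rounds add rather than multiply. Regularity is what carries accuracy from one sample to the next.

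\begin{theorem}\label{t:ms}
This mechanism is $36JA^8$-DP. If $(x,\theta)$ is regular, then $\|h_{\hat\theta}-h_\theta\|_\mu\le22J$ with probability at least $1-(2J+1)e^{-A}$.
\end{theorem}

\subsection{Full Releases and General Norms}

A mean square guarantee leaves a few coordinates uncontrolled, and their positions are private. To repair them we apply Theorem \ref{t:ms} to curves indexed by random pools of coordinates. Each application halves the number of bad coordinates. This gives our main result.

\begin{theorem}\label{t:main}
Every release problem $\mcS\subset\mcX\times\mbR^k$ that satisfies the $(\kappa,\alpha)$-packing condition in the maximum norm has a mechanism that is $CL^{10}\kappa$-DP and $CL^2\alpha$-accurate.
\end{theorem}

A different argument, with a larger but still subpolynomial loss, covers all other measures of error.

\begin{theorem}\label{t:metric}
Let the answers of $\mcS$ lie in a metric space and be covered by at most $e^K$ balls of radius $\alpha$, where $K\ge2$. Put $s=\lceil\sqrt{\log_2K}\,\rceil$. If $\mcS$ satisfies the $(\kappa,\alpha)$-packing condition in this metric, then it has a mechanism that is $C2^s\kappa$-DP and $Cs2^s\alpha$-accurate.

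For any norm on $\mbR^k$, the same holds without the covering assumption, with $K=k\log(41k^2)$.
\end{theorem}

Return to the maximum norm. Let $\err(\epsilon)$ be the infimum of the errors achievable under $\epsilon$-DP, and let $\alpha_*(\kappa)$ be the infimum of the $\alpha$ for which the $(\kappa,\alpha)$-packing condition holds.

\begin{corol}\label{c:char}
For every release problem,
\[
\tfrac12\alpha_*(2\epsilon)\ \le\ \err(\epsilon)\ \le\ CL^2\,\alpha_*\!\big(\epsilon/(CL^{10})\big).
\]
If $\mcX$ is a cone in a normed space and the summary satisfies $f(tx)=tf(x)$ for all $t>0$, then
\[
\alpha_*(1)/(4\epsilon)\ \le\ \err(\epsilon)\ \le\ CL^{12}\alpha_*(1)/\epsilon.
\]
\end{corol}

The second case includes shortest-path distances, cut values and matching weights, viewed as functions of private edge weights. We also find that relaxing privacy gains little if the relaxed guarantee still grows linearly with the size of a group.

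\begin{corol}\label{c:kl}
Suppose an $\alpha$-accurate mechanism satisfies $\KL(P_y\|P_x)\le\kappa d(x,y)$ for all $x,y$. Then there is a mechanism that is $CL^{10}\kappa$-DP and $CL^2\alpha$-accurate.
\end{corol}

\section{Privacy for Statistical Estimation}

Let $x$ be an iid sample of size $n$ from a distribution $P$ on a countable record space, and let $d$ be Hamming distance. The target is $\theta(P)\in\mbR^k$, where $P$ ranges over an arbitrary model. A robust estimator returns one point from a corrupted sample. As in list-decodable estimation \cite{CSV}, we allow several.

A \emph{list estimator of rate $\kappa$} assigns a list $\mcL(y,r)$ of at most $e^{\kappa r}$ points to every dataset $y$ and integer $r\ge0$. It \emph{$\alpha$-decodes $\theta$ from $x$} if $\mcL(y,r)$ has a point within $\alpha$ of $\theta$ whenever $d(x,y)\le r$.

\begin{theorem}\label{t:list}
Let $0<\beta<1/2$. All probability bounds below are uniform over the model.
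\begin{enumerate}
\item If an $\epsilon$-DP estimator has error at most $\alpha$ with probability $1-\beta/4$, then some list estimator of rate $2\epsilon$ will $2\alpha$-decode $\theta(P)$ from $x$ with probability $1-\beta$.
\item If a list estimator of rate $\kappa$ will $\alpha$-decode $\theta(P)$ from $x$ with probability $1-\beta$, then some $CL^{10}\log(2/\beta)\kappa$-DP estimator has error at most $CL^2\alpha$ with probability $1-2\beta$.
\end{enumerate}
\end{theorem}

For $r<(\log2)/\kappa$ the list has a single point, so the definition contains ordinary robustness. In low dimensions that part already suffices \cite{AUZ}. Theorem \ref{t:list} identifies the further property needed in high dimensions.

\section{Application to Distinct Counts}

A \emph{turnstile stream} of length $T$ has, at each time, an insertion of an item, a deletion of an item, or a blank. Let $f_t(x)$ be the number of items with more insertions than deletions up to time $t$. We use Hamming distance on streams, which gives event-level privacy.

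For $\epsilon\le1$, Jain et al.\ \cite{JKRSS} proved that releasing $f=(f_1,\dots,f_T)$ requires error $\Omega(\min\{T^{1/4}\epsilon^{-3/4},T\})$. Their bound applies even to \emph{offline} mechanisms, which see the whole stream. For constant $\epsilon$, the best published upper bounds we know are $\tilde O(T^{1/2})$ under pure DP \cite{HSS} and $\tilde O(T^{1/3})$ under approximate DP \cite{JKRSS}. Both are achieved online, and \cite{ACS} highlights the remaining gap. Counting answers closes the gap for offline mechanisms.

\begin{theorem}\label{t:distinct}
For $T\ge2$ and $0<\epsilon\le1$, there is an offline $\epsilon$-DP mechanism that releases $f$ with maximum error $O(T^{1/4}\epsilon^{-3/4}\log^{12}T)$ with probability at least $0.99$.
\end{theorem}

\section{Conclusions}

The error that pure DP forces on a $k$-dimensional summary is governed by the packing numbers of its local answer sets. The factor of $k$ lost by earlier general mechanisms can be reduced to a polylogarithmic one in the maximum norm, and to a subpolynomial one in every norm. In the maximum norm the reduction comes from regularization, which replaces inconsistent local covers by a fit that changes slowly with the data.

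Several questions remain. We have not optimized the logarithmic exponents, and we do not know whether a polylogarithmic loss is possible for Euclidean error. Our mechanisms see the entire dataset, so Theorem \ref{t:distinct} does not give continual release. Finally, the packing numbers may themselves be hard to evaluate. For all-pairs distances in an $n$-vertex graph, the pure DP error lies between $\tilde\Omega(n^{1/4})$ \cite{Bodwin} and $\tilde O(n^{1/2})$ \cite{APSD}. Corollary \ref{c:char} turns that gap into a question about graph metrics alone.

\appendix
\clearpage
\begin{center}{\bf\large Supplemental Material}\end{center}

\section{Proofs}

\subsection{The Mean Square Release}

\begin{proof}[Proof of Lemma \ref{l:env}]
For every $y$ we have $\|z-u_x\|_2^2\le2\|z-u_y\|_2^2+2\lambda d(x,y)$. Together with the choice $y=x$, this gives
\[
e^{-\|z-u_x\|_2^2/2}\le g_x(z)\le e^{-\|z-u_x\|_2^2/4}.
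\]
The function $g_x$ is lower semicontinuous, hence measurable, and its integral is positive and finite. By the triangle inequality, $g_x\le e^{\lambda d(x,x')/2}g_{x'}$ for all $x,x'$. The integrals obey the same bound, so the normalized densities have ratio at most $e^{\lambda d(x,x')}$. Finally,
\[
P_x(\|z-u_x\|_2^2>16m)\le\frac{e^{-2m}\int e^{-\|w\|_2^2/8}\,dw}{\int e^{-\|w\|_2^2/2}\,dw}=(2e^{-2})^m\le e^{-m}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:fit}]
We drop the superscript $\ell$. The objective is a convex quadratic on a simplex. At the minimizer, its derivative toward any $\nu$ is nonnegative. Expanding around the minimizer therefore gives
\begin{equation}\label{e:convex}
Q_x(\nu)-Q_x(\nu_x)\ge\|h_\nu-v_x\|_\ell^2+A^{-2}\|h_\nu-v_x\|_{\ell+1}^2,
\end{equation}
with the first term omitted when $\ell=0$.

Take $\nu=\nu_y$, and add the same inequality with $x$ and $y$ exchanged. On the left only the costs remain, so
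\[
2A^{-2}\|v_x-v_y\|_{\ell+1}^2\le\frac A{2^\ell}\big[\rho_x(\nu_y)-\rho_y(\nu_y)+\rho_y(\nu_x)-\rho_x(\nu_x)\big]\le\frac{2A}{2^\ell}d(x,y).
\]
Since $m_{\ell+1}=36\cdot2^\ell A^5$, this is \eqref{e:sens}.

Now let $\nu$ be the point mass at $\theta$. Then $Q_x(\nu)\le\|z_\ell-h_\theta\|_\ell^2+1$, while $Q_x(\nu_x)\ge2^{-\ell}A\rho_x(\nu_x)$. Substituting in \eqref{e:convex} gives \eqref{e:oracle}. For $\ell=0$, the same comparison gives $A\rho_x(\nu_x)\le1$.
\end{proof}

The next lemma compares sample and population norms, uniformly over all mixtures of small cost.

\begin{lemma}\label{l:sample}
Let $(x,\theta)$ be regular and $R\ge1$. Let $\|\cdot\|$ be the root mean square over $m\ge18A^4R$ independent points from $\mu$. With probability at least $1-e^{-R}$, every $\nu$ with $\rho_x(\nu)\le R$ satisfies
\[
\big|\,\|h_\nu-h_\theta\|-\|h_\nu-h_\theta\|_\mu\,\big|\le3.
\]
\end{lemma}
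\begin{proof}
For each integer $r\ge1$, fix a maximal $1$-separated subset $F_r$ of $\{h_\eta:\rho_x(\eta)\le r\}$. Then $|F_r|\le e^r$. For $c\in F_r$ and $c'\in F_{r'}$, the function $(c-h_\theta)(c'-h_\theta)$ takes values in $[-A^2,A^2]$. By Hoeffding's inequality, its sample and population means differ by at most
\[
t(r,r')=\sqrt{2A^4(2r+2r'+R)/m},
\]
except with probability $2e^{-2r-2r'-R}$. Summed over $r,r',c,c'$, these probabilities total at most $2e^{-R}/(e-1)^2\le e^{-R}$. Assume that all the bounds hold.

For $\eta\in\Theta$, let $r_\eta=\lfloor\rho_x(\eta)\rfloor+1$ and choose $c_\eta\in F_{r_\eta}$ with $\|c_\eta-h_\eta\|_\infty\le1$. Put $c_\nu=\sum_\eta\nu(\eta)c_\eta$. We have $\sum_\eta\nu(\eta)r_\eta\le R+1$, so expanding the square and applying Jensen's inequality gives
\[
\big|\,\|c_\nu-h_\theta\|^2-\|c_\nu-h_\theta\|_\mu^2\,\big|
\le\sum_{\eta,\eta'}\nu(\eta)\nu(\eta')t(r_\eta,r_{\eta'})
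\le\sqrt{2A^4(5R+4)/m}\le1.
\]
The two norms of $c_\nu-h_\theta$ therefore differ by at most $1$. Replacing $c_\nu$ by $h_\nu$ changes each norm by at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ms}]
By \eqref{e:convex}, the values of $v_x^\ell$ on sample $\ell+1$ do not depend on the choice of minimizer, and they are continuous in $z_\ell$. Each envelope is thus jointly measurable in $(z_\ell,z_{\ell+1})$. Given the samples and the earlier releases, each round is $36A^8$-DP by \eqref{e:sens} and Lemma \ref{l:env}. Composition gives the privacy claim.

For accuracy, consider the following $2J+1$ events.
\begin{enumerate}
\item[(a)] For each $\ell=1,\dots,J$, the conclusion of Lemma \ref{l:sample} holds for sample $\ell$ with $R=2^\ell A$.
\item[(b)] For each $\ell=0,\dots,J-1$, we have $\|z_{\ell+1}-v_x^\ell\|_{\ell+1}\le4$.
\item[(c)] Every $\eta\in\Theta$ satisfies $\|h_\eta-h_\theta\|_\mu^2\le\|h_\eta-h_\theta\|_J^2+1$.
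\end{enumerate}
Each fails with probability at most $e^{-A}$. For (a) and (b) this follows from Lemmas \ref{l:sample} and \ref{l:env}. For (c), Hoeffding's inequality and a union bound give $|\Theta|e^{-2m_J/A^4}\le e^{2^J(1-36A)}\le e^{-A}$. Assume that all these events hold.

Let $E_\ell=\|z_\ell-h_\theta\|_\ell$. We show by induction that $E_\ell\le11\ell-4$. Since $e^{1/2}<2$, regularity implies $\|h_\eta-h_\theta\|_\infty\le1$ whenever $\rho_x(\eta)\le1/2$. By Lemma \ref{l:fit} and Markov's inequality, $\nu_x^0$ gives mass at most $2/A$ to the other candidates. Hence $\|v_x^0-h_\theta\|_\infty\le3$, and (b) gives $E_1\le7$.

Suppose the bound holds for some $1\le\ell<J$. Then $E_\ell^2+1\le A^2$, so \eqref{e:oracle} gives
\[
\rho_x(\nu_x^\ell)\le2^\ell A\qquad\text{and}\qquad\|v_x^\ell-h_\theta\|_\ell\le E_\ell+1.
\]
Event (a) is uniform in $\nu$, so it applies to $\nu_x^\ell$ even though this mixture depends on the samples. Using (a) for samples $\ell$ and $\ell+1$ yields $\|v_x^\ell-h_\theta\|_{\ell+1}\le E_\ell+7$. By (b), $E_{\ell+1}\le E_\ell+11$.

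Finally, the choice of $\hat\theta$ gives $\|h_{\hat\theta}-h_\theta\|_J\le2E_J$. By (c), $\|h_{\hat\theta}-h_\theta\|_\mu\le2E_J+1\le22J$.
\end{proof}

\subsection{The Full Release}

In this subsection we rescale $d$ and the distance between answers so that $\kappa=1$ and $\alpha=1/2$. Several steps restrict the instances or candidates by a public condition. If nothing survives such a restriction, the step returns a fixed value, which costs no privacy. We begin by locating the answer crudely.

\begin{lemma}\label{l:loc}
Suppose $\mcS$ satisfies the $(1,1/2)$-packing condition in the maximum norm. There is a $10$-DP mechanism that outputs a cube $U$ with integer corners and side $40k$ such that, on every instance $(x,\theta)$, we have $\theta\in U$ with probability at least $9/10$.
\end{lemma}
\begin{proof}
Partition $\mbR^k$ into half-open cubes of side $40k$, shifted by a public uniform element of $\{0,\dots,40k-1\}^k$. Call a point \emph{deep} if it is more than $1/2$ from the boundary of its cube. In each coordinate at most two shifts put a boundary within $1/2$ of a given point. A fixed point is therefore deep with probability at least $19/20$.

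For a cube $U$, let $\delta_x(U)$ be the infimum of $d(x,y)$ over instances $(y,\eta)$ with $\eta$ a deep point of $U$, where $\inf\emptyset=\infty$. Choose $U$ with probability proportional to $e^{-5\delta_x(U)}$.

Deep points of different cubes are more than $1/2$ apart. If $x$ belongs to an instance, then \eqref{e:pack} shows, for every $i\ge1$, that fewer than $i$ cubes have $\delta_x(U)<\log i$. The weights at $x$ are thus summable. Weights at two datasets $x,y$ differ by a factor of at most $e^{5d(x,y)}$, so the mechanism is defined everywhere and is $10$-DP. If $(x,\theta)$ is an instance with $\theta$ deep, the cube of $\theta$ has weight $1$, and the others have total weight at most $\sum_{i\ge2}i^{-5}<1/20$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Candidates.} Obtain $U$ from Lemma \ref{l:loc}. Round each answer in $U$ to a nearest point of $(\frac12\mbZ)^k$ by a fixed rule, and let $\Theta$ be the set of results. Then $|\Theta|\le(81k)^k$. For $\eta\in\Theta$, let $\rho_x(\eta)$ be the infimum of $d(x,y)$ over the instances $(y,\eta')$ with $\eta'\in U$ rounding to $\eta$. These costs satisfy $|\rho_x-\rho_y|\le d(x,y)$. Set
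\[
J=\lceil\log_2(k\log(81k))\rceil,\qquad A=300J.
\]

Fix the true instance, assume that its answer lies in $U$, and write $\theta$ for the rounded answer. Then $\rho_x(\theta)=0$. Rounding moves a point by at most $1/4$. So for every $r'>r$, a $1$-separated set of candidates of cost at most $r$ comes from a $1/2$-separated subset of $\mcS(x,r')$. Letting $r'$ decrease to $r$ gives
\begin{equation}\label{e:rounded}
N(\{\eta\in\Theta:\rho_x(\eta)\le r\},1)\le e^r\qquad\text{for all }r\ge0.
\end{equation}

\emph{Halving the bad coordinates.} Suppose we have a public vector $a\in\mbR^k$, a threshold $t\ge0$, and an integer $s\ge1$, such that $|\theta_j-a_j|>t$ for at most $s$ indices $j$. We will release $a'$ such that $|\theta_j-a'_j|>t+3A$ for at most $s/2$ indices.

For $\eta\in\Theta$, define the thresholded residual
\[
w_j(\eta)=\operatorname{sign}(\eta_j-a_j)\,(|\eta_j-a_j|-t)_+.
\]
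Let $\Theta'$ consist of the candidates for which $w(\eta)$ has at most $s$ nonzero entries. It contains $\theta$.

Let $\mu$ be the law of a pair $(I,\psi)$ with independent components. The pool $I\subset\{1,\dots,k\}$ contains each index independently with probability $1/(2s)$. The function $\psi:\mbR\to[0,A]$ is linear between consecutive multiples of $A$, which we call knots. It has $\psi(0)=0$, and its values at the other knots are independent and uniform on $\{0,A\}$. Only finitely many knots are relevant, so the space $\Omega$ may be taken finite. Define
\[
h_\eta(I,\psi)=\max_{j\in I}\psi(w_j(\eta)),
\]
with value $0$ when $I$ is empty. Thresholding, applying $\psi$, and taking a maximum are all $1$-Lipschitz, so $\|h_\eta-h_{\eta'}\|_\infty\le\|\eta-\eta'\|_\infty$. By \eqref{e:rounded}, the pair $(x,\theta)$ is regular. Theorem \ref{t:ms}, applied to $\Theta'$, returns $\hat\theta\in\Theta'$ with
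\begin{equation}\label{e:close}
\|h_{\hat\theta}-h_\theta\|_\mu\le22J,
\end{equation}
except with probability $(2J+1)e^{-A}$.

Let $V$ be the union of the supports of $w(\hat\theta)$ and $w(\theta)$, so that $|V|\le2s$. Let $B\subset V$ be the set of $j$ with $|w_j(\hat\theta)-w_j(\theta)|>3A$. The events $I\cap V=\{j\}$, for $j\in B$, are disjoint, and each has probability at least
\[
\frac1{2s}\Big(1-\frac1{2s}\Big)^{2s-1}\ge\frac1{2es}.
\]
On the event for $j$, the two curves take the values $\psi(w_j(\hat\theta))$ and $\psi(w_j(\theta))$.

We claim that if $|b-b'|>3A$, then $|\psi(b)-\psi(b')|\ge A/2$ with probability at least $1/4$. Assume $|b|\ge|b'|$, so that $|b|>3A/2$. The two knots enclosing $b$ are nonzero and differ from those enclosing $b'$. Conditionally on $\psi(b')$, the value $\psi(b)$ therefore equals each of $0$ and $A$ with probability at least $1/4$. One of these is at least $A/2$ from $\psi(b')$, which proves the claim. It follows that
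\[
\|h_{\hat\theta}-h_\theta\|_\mu^2\ge|B|\cdot\frac1{2es}\cdot\frac14\cdot\frac{A^2}4.
\]
With \eqref{e:close}, this gives $|B|\le32e(22/300)^2s<s/2$. Put $a'=a+w(\hat\theta)$. For $j\notin B$,
\[
|\theta_j-a'_j|\le|\theta_j-a_j-w_j(\theta)|+|w_j(\theta)-w_j(\hat\theta)|\le t+3A,
\]
as required.

\emph{Iteration.} Start from $(a,t,s)=(0,0,k)$, and repeatedly replace $(a,t,s)$ by $(a',t+3A,\lfloor s/2\rfloor)$. After $\lfloor\log_2k\rfloor+1\le J$ steps we have $s=0$, and we output $a$. Including rounding, its error is at most $3AJ+1/4\le CL^2$. The failure probability is at most $1/10+J(2J+1)e^{-300J}<1/4$.

The privacy part of Theorem \ref{t:ms} does not require regularity, so every step is private whether or not the earlier ones succeeded. The total budget is at most $10+36J^2A^8\le CL^{10}$. Undoing the rescaling completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:metric}]
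Let $Y$ be the set of centers of the cover, and let $B(\theta,a)$ be the set of centers within $a$ of $\theta$. Say that a family $(\pi_x)_{x\in\mcX}$ of finite measures on $Y$ has \emph{type} $(\lambda,a,R)$ if $\pi_x\le e^{\lambda d(x,y)}\pi_y$ for all $x,y$, and every instance $(x,\theta)$ satisfies
\[
\pi_x(Y)\le1,\qquad\pi_x(B(\theta,a))\ge e^{-R}.
\]
The uniform distribution has type $(0,\alpha,K)$. Given a family of type $(\lambda,a,R)$ and an integer $q\ge2$, we construct one of type
\begin{equation}\label{e:type}
\big(2\lambda+2,\ a+2q\alpha,\ R/q+\log(5q)\big).
\end{equation}
Put $a_j=a+2j\alpha$ and, with $\sup\emptyset=0$, define
\[
\pi_x^{(j)}(c)=\sup_{(y,\eta)\in\mcS:\ c\in B(\eta,a_j)}e^{-(2\lambda+2)d(x,y)}\frac{\pi_y(c)}{\pi_y(B(\eta,a_{j+1}))},
\qquad
\pi'_x=\frac1{5q}\sum_{j=0}^{q-1}\pi_x^{(j)}.
\]
The denominators are positive, and the triangle inequality gives $\pi'_x\le e^{(2\lambda+2)d(x,y)}\pi'_y$.

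Fix an instance $(x,\theta)$. For each integer $r\ge1$, let $F_r$ be a maximal $\alpha$-separated subset of $\mcS(x,r)$, so that $|F_r|\le e^r$. Consider a pair $(y,\eta)$ in the supremum with $r-1\le d(x,y)<r$, and choose $\xi\in F_r$ within $\alpha$ of $\eta$. Then
\[
c\in B(\xi,a_j+\alpha)\subset B(\eta,a_{j+1}).
\]
The middle set has positive $\pi_x$-mass, because $\xi$ is an answer. Replacing $\pi_y$ by $\pi_x$ in both numerator and denominator costs a factor of at most $e^{2\lambda d(x,y)}$. The term for $(y,\eta)$ is therefore at most $e^{-2(r-1)}\pi_x(c\mid B(\xi,a_j+\alpha))$. Bound the supremum by the sum over $r$ and $\xi$, and then sum over $c$. This gives
\[
\pi_x^{(j)}(Y)\le\sum_{r\ge1}e^re^{-2(r-1)}=\frac{e^2}{e-1}<5,
\]
and so $\pi'_x(Y)\le1$.

The $q$ ratios $\pi_x(B(\theta,a_j))/\pi_x(B(\theta,a_{j+1}))$ have product at least $e^{-R}$, so one of them is at least $e^{-R/q}$. For that $j$, the choice $(y,\eta)=(x,\theta)$ gives $\pi'_x(B(\theta,a_j))\ge e^{-R/q}/(5q)$. This proves \eqref{e:type}.

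Apply \eqref{e:type} $s$ times with $q=2^s$. Since $q^s\ge K$, we reach a family $\pi$ of type $(\lambda,a,R)$ with
\[
\lambda\le2^{s+1},\qquad a\le(1+2sq)\alpha,\qquad R\le1+2\log(5q).
\]
Let $\delta_x(c)$ be the infimum of $d(x,y)$ over instances $(y,\eta)$ with $c\in B(\eta,a)$. Put $\gamma=(R+\log10)/\log2$, and output $c$ with probability proportional to $\pi_x(c)e^{-\gamma\delta_x(c)}$. This is $2(\lambda+\gamma)$-DP.

On an instance $(x,\theta)$, the centers in $B(\theta,a)$ have total weight at least $e^{-R}$. Suppose $c\notin B(\theta,a+\alpha)$. Every answer within $a$ of $c$ is more than $\alpha$ from $\theta$, so \eqref{e:pack} gives $\delta_x(c)\ge\log2$. These centers have total weight at most $2^{-\gamma}=e^{-R}/10$. The error is thus at most $a+\alpha$ with probability at least $9/10$.

For a norm on $\mbR^k$, use coordinates in an Auerbach basis, so that $\|v\|_\infty\le\|v\|\le k\|v\|_\infty$. The packing condition then holds in the maximum norm too, and Lemma \ref{l:loc} provides a cube $U$. The grid of spacing $1/k$ in its closure has at most $(41k^2)^k$ points and covers $U$ at radius $1/2$ in the given norm. Apply the first part to the instances with answers in $U$. The total failure probability is at most $1/5$.
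\end{proof}

\subsection{The Consequences}

\begin{proof}[Proof of Corollary \ref{c:char}]
The first claim combines Theorems \ref{t:lower} and \ref{t:main}. In the homogeneous case, $\mcS(tx,tr)=t\,\mcS(x,r)$. The $(\kappa,\alpha)$- and $(\kappa/t,t\alpha)$-packing conditions are therefore equivalent, and $\alpha_*(\kappa)=\alpha_*(1)/\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:kl}]
Take a $2\alpha$-separated set of $n\ge2$ points in $\mcS(x,r)$. One of the balls of radius $\alpha$ around them has $P_x$-probability at most $1/n$. It has $P_y$-probability at least $3/4$ for some $y$ with $d(x,y)\le r$. By data processing,
\[
\kappa r\ge\frac34\log\frac{3n}4+\frac14\log\frac n{4(n-1)}\ge\frac16\log n.
\]
The last step can be checked directly for $n=2$. For $n\ge3$ it holds because the middle expression exceeds $\frac34\log n-0.57$. The $(6\kappa,2\alpha)$-packing condition thus holds, and Theorem \ref{t:main} applies.
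\end{proof}

\begin{proof}[Proof of Theorem \ref{t:list}]
For the first part, let $\mcS$ contain the pairs $(x,\theta)$ for which the estimator, run on $x$, is within $\alpha$ of $\theta$ with probability at least $3/4$. By Markov's inequality, $(x,\theta(P))\in\mcS$ with probability at least $1-\beta$. Let $\mcL(y,r)$ be a maximal $2\alpha$-separated subset of $\mcS(y,r)$. It has at most $e^{2\epsilon r}$ points by Theorem \ref{t:lower}, and these lists $2\alpha$-decode $\theta$ from $x$ for every $(x,\theta)\in\mcS$.

For the second part, let $\mcS$ contain the pairs $(x,\theta)$ for which the lists $\alpha$-decode $\theta$ from $x$. Then $\mcS(y,r)$ is covered by the balls of radius $\alpha$ around $\mcL(y,\lfloor r\rfloor)$, so the $(\kappa,2\alpha)$-packing condition holds. Apply Theorem \ref{t:main} and take the coordinatewise median of $O(\log(2/\beta))$ runs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:distinct}]
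We combine Maurey's subsampling method with the dyadic sensitivity bound of \cite{JKRSS}. We also use the dual Sudakov inequality of Pajor and Tomczak-Jaegermann \cite[Section 3.3]{LT}: for any seminorm $\|\cdot\|$ on $\mbR^m$, the Euclidean ball of radius $b$ is covered by at most $\exp\{Cb^2(\E\|Z\|)^2/\gamma^2\}$ seminorm balls of radius $\gamma$, where $Z$ is standard Gaussian.

Here $k=T$. Let $1/T\le\kappa\le1$ and $\gamma_0=L^2T^{1/4}\kappa^{-3/4}$. We show that every $\mcS(x,r)$ is covered by at most $e^{\kappa r}$ balls of radius $C\gamma_0$.

Let $d(x,y)\le r$. Renaming the items absent from $x$ changes neither $f(y)$ nor $d(x,y)$. We may therefore assume that both streams use a set of at most $2T$ items that depends only on $x$. For an item $i$, let $x^i$ be the stream $x$ with all other items blanked, and put
\[
g_i=f(y^i)-f(x^i)\in\{-1,0,1\}^T.
\]
Then $f(y)-f(x)=\sum_ig_i$. Given $x$, the vector $g_i$ is determined by the edits that turn $x^i$ into $y^i$. There are at most $2r$ edits over all items. Each consists of an item, a time and a new symbol, and so has at most $6T^2$ possible values.

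Let $\xi_i$ be independent Bernoulli variables of mean $p=\kappa/(16\log(6T^2+1))$. Call an item \emph{heavy} if it occurs more than $w=\sqrt{\kappa T}$ times in $x$ and $y$ together, and \emph{light} otherwise. Write
\[
f(y)-f(x)=\underbrace{\sum_i\frac{\xi_i}pg_i}_{G_1}
+\underbrace{\sum_{i\text{ heavy}}\Big(1-\frac{\xi_i}p\Big)g_i}_{G_2}
+\underbrace{\sum_{i\text{ light}}\Big(1-\frac{\xi_i}p\Big)g_i}_{G_3}.
\]

\emph{The sampled part.} With probability at least $3/4$, the items with $\xi_i=1$ have at most $8pr$ edits in total. In that case $G_1$ belongs to a set, independent of $y$, of size at most $(6T^2+1)^{8pr}=e^{\kappa r/2}$.

\emph{The heavy remainder.} There are at most $2T/w$ heavy items. In each coordinate, the terms of $G_2$ are independent and centered, with absolute value and variance at most $1/p$. By Bernstein's inequality and a union bound, with probability at least $3/4$,
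\[
\|G_2\|_\infty\le C\Big(\sqrt{\frac{TL}{wp}}+\frac Lp\Big)\le C\gamma_0.
\]
The last step uses $\kappa T\ge1$.

\emph{The light remainder.} For $g\in\mbR^T$, set $g(0)=0$ and let $Dg$ list the increments of $g$ over the dyadic intervals contained in $(0,T]$. Then $g=WDg$, where row $t$ of $W$ sums the at most $CL$ intervals in the binary decomposition of $(0,t]$. In particular, $\E\|WZ\|_\infty\le CL$.

If $i$ is light, then $g_i$ changes value at most $w$ times. At each dyadic level, $Dg_i$ therefore has at most $w$ nonzero entries, each at most $2$ in absolute value. Hence $\|Dg_i\|_2^2\le CwL$. At most $2r$ of the $g_i$ are nonzero, so independence and Markov's inequality give
\[
\|DG_3\|_2^2\le CrwL/p
\]
with probability at least $3/4$. By the dual Sudakov inequality, the image of this Euclidean ball under $W$ is covered by at most $\exp\{CrwL^3/(p\gamma^2)\}$ balls of radius $\gamma$. Since $L^2\sqrt w/\kappa=\gamma_0$, this number is at most $e^{\kappa r/2}$ when $\gamma$ is a large enough constant multiple of $\gamma_0$.

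For each $y$, the three events hold together with positive probability. This proves the covering claim, and hence the $(\kappa,C\gamma_0)$-packing condition.

Apply Theorem \ref{t:main} with $\kappa=\epsilon/(C'L^{10})$ for a large constant $C'$, and take the median of a constant number of runs. The result is $\epsilon$-DP and has error at most $CL^{23/2}T^{1/4}\epsilon^{-3/4}$ with probability at least $0.99$. If this $\kappa$ is below $1/T$, the claimed bound is at least a constant multiple of $T$, and releasing zero suffices.
\end{proof}

\end{document}
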